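\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Symb}{\mathcal{A}}
\newcommand{\Press}{\mathrm{P}}
\newcommand{\PF}{\mathrm{Z}}
\newcommand{\Hor}{\mathsf{H}}
\newcommand{\Ver}{\mathsf{V}}
\newcommand{\Ren}{\mathsf{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\zero}{\boldsymbol{0}}

\begin{document}

\title[Poly-time approximation for pressure at all activities]{Poly-time approximation for pressure of $\Z^2$ lattice models at all activities and temperatures}
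\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pressure of the hard-core model on $\Z^2$ can be approximated within $1/N$, deterministically and in time polynomial in $N$, at every activity. The same holds for every isotropic nearest-neighbour interaction on two symbols, for the two-type Widom-Rowlinson model at every activity, and for the ferromagnetic Potts model at every temperature. Critical parameters are included, and the degree of the polynomial does not depend on the activity or the temperature. No decay of correlations is used. Instead, we show that the partition function of an $n \times n$ torus is within a constant factor of $e^{\Press n^2}$, where $\Press$ is the pressure, and that this bound alone makes a tensor renormalization algorithm converge at a polynomial rate.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

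The \emph{pressure} $\Press$ of a lattice model is the exponential growth rate, per site, of its partition function on large boxes. On $\Z^2$ it is rarely known in closed form, so one asks how fast it can be computed. As in \cite{abmp}, an algorithm is called \emph{poly-time} if, given $N \in \N$, it returns a number within $1/N$ of $\Press$ in time polynomial in $N$. Applying transfer matrices to a box of side of order $N$ takes time $e^{O(N)}$.

Poly-time algorithms were found by Gamarnik and Katz \cite{gk} under strong spatial mixing, and by Pavlov \cite{pavlov} for the hard square entropy; see also \cite{mp}. Adams, Brice\~no, Marcus and Pavlov \cite{abmp} carried this approach into the non-uniqueness region. They represent $\Press$ through a limit of conditional probabilities at a periodic point, and obtain an algorithm whenever that limit is approached exponentially fast. They verify this for the ferromagnetic Potts model away from the critical temperature, for the Widom-Rowlinson model at small and at large activities, and for the hard-core model at activities $\gamma < 2.48$ and $\gamma > 468$.

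For the hard-core model, strong spatial mixing is known for $\gamma < 2.538$ \cite{sssy}, and contour methods give algorithms for sufficiently large $\gamma$ \cite{hpr}. Phase coexistence is known for $\gamma > 5.3506$ \cite{bcgrt}. A single transition is expected near $3.796$, but its uniqueness is open (see \cite{hp}). We know of no earlier poly-time algorithm, even a randomized one, in the intermediate range. The recent algorithm of Liu and Yin \cite{ly} for arbitrary bipartite graphs takes time $\exp(\tilde{O}(n^{1/3}))$ on $n$ vertices, and the randomized algorithm of Jerrum and Sinclair \cite{js} concerns the ferromagnetic Ising model. At a continuous transition correlations should decay only polynomially, so a method based on exponential convergence cannot be expected to cover all activities.

Here we remove the restriction on the parameters. Our main result, Corollary \ref{main}, is a deterministic poly-time algorithm for each of the following:
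\begin{itemize}
\item every isotropic nearest-neighbour interaction on two symbols, in particular the hard-core model at every activity and the ferromagnetic and antiferromagnetic Ising models in any field;
\item the two-type Widom-Rowlinson model at every activity, and more generally every attractive three-symbol interaction with spin-flip symmetry;
\item the ferromagnetic Potts model with any number $q$ of types, at every temperature.
\end{itemize}
The degree of the polynomial is an absolute constant in the first two cases and depends only on $q$ in the third. In \cite{abmp} it depends on a mixing rate. For Potts, this uniformity is the main gain, since the critical pressure can by now be obtained from the rigorous solution of the six-vertex model \cite{dkkmt}. We also extend the representation formulas of \cite{abmp} for the hard-core and two-type Widom-Rowlinson models to all activities.

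In place of spatial mixing we use the inequality
\begin{equation}
\label{intro-bound}
\PF(\T_n) \leq K e^{\Press n^2},
\end{equation}
where $\PF(\T_n)$ is the partition function of the $n \times n$ torus and $K$ does not depend on $n$. Theorem \ref{algorithm} says that (\ref{intro-bound}) implies a poly-time algorithm for any isotropic nearest-neighbour interaction. The algorithm is a reflection-symmetric variant of the tensor renormalization methods of Levin and Nave \cite{ln} and Xie et al.\ \cite{xie}. It repeatedly joins four blocks into one and compresses their boundary states. Kennedy and Rychkov analysed tensor renormalization rigorously in perturbative regimes (see \cite{kr}). Our analysis rests on two points. First, we measure errors in a chessboard seminorm, in the spirit of \cite{fils,hp}, which behaves exactly multiplicatively when blocks are joined. Second, (\ref{intro-bound}) forces the normalized Euclidean norm of a block to grow only polynomially with its side. This is a rigorous counterpart of the logarithmic corner terms of Cardy and Peschel \cite{cp}. It allows compression to polynomial dimension, much as logarithmic R\'enyi entropy does for matrix product states \cite{vc}.

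We then prove (\ref{intro-bound}) without knowing which phase the model is in. For two symbols it holds with $K = 4$. The proof joins two independent copies of a torus into a double cover, using the cluster swapping of van den Berg \cite{vdb} and Sheffield \cite{sheffield}. The resulting inequality reverses, up to a constant, Ruozzi's inequality for covers \cite{ruozzi}. For Widom-Rowlinson we add a duplicate-variable argument in the style of Ginibre \cite{ginibre}. For Potts we use the random-cluster model and the crossing estimate of K\"ohler-Schindler and Tassion \cite{kst}.

One family from \cite{abmp} is not settled here. For the Widom-Rowlinson model with three or more types, we only reduce the problem to (\ref{intro-bound}); see Remark \ref{open}.

Sections \ref{sec-prelim} and \ref{sec-models} fix notation and introduce the models. Section \ref{sec-tiles} develops the linear algebra behind the algorithm. Section \ref{sec-covers} contains the double cover inequalities, and Section \ref{sec-torus} proves (\ref{intro-bound}) model by model. Section \ref{sec-rep} treats pressure representation, and Section \ref{sec-alg} gives the algorithm and the main result.

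\section{Definitions and preliminaries}
\label{sec-prelim}

\subsection{Interactions and pressure}

Let $\Symb$ be a finite alphabet with $|\Symb| \geq 2$. An \emph{isotropic nearest-neighbour (n.n.) interaction} is given by site weights $a: \Symb \to (0,\infty)$ and symmetric bond weights $w: \Symb^2 \to [0,\infty)$, with $w \not\equiv 0$. The same $w$ is used on horizontal and vertical bonds. In the notation of \cite{abmp}, the weights are the values of $e^{-\Phi}$, and the zeros of $w$ are the forbidden pairs. The \emph{partition function} of a finite graph $G$ is
\begin{equation}
\PF(G) := \sum_{\sigma \in \Symb^{V(G)}} \prod_{x \in V(G)} a(\sigma_x) \prod_{xy \in E(G)} w(\sigma_x,\sigma_y).
\end{equation}
Dividing the summands by $\PF(G)$ gives the \emph{Gibbs measure} on $G$. The \emph{pressure} is
\begin{equation}
\Press := \lim_{n \to \infty} n^{-2} \log \PF([1,n]^2 \cap \Z^2).
\end{equation}

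\subsection{Tori}

For even $n \geq 4$, let $\T_n := \Z^2/n\Z^2$. A \emph{plaquette} is a unit square of the lattice. Its \emph{weight} in a configuration is the product of $a^{1/4}$ over its four sites and $w^{1/2}$ over its four bonds. On a torus, the weight of a configuration is the product of its plaquette weights. The following fact is standard.

\begin{lemma}
\label{torus-limit}
We have $\Press = \lim_{m \to \infty} (2m)^{-2}\log \PF(\T_{2m})$.
\end{lemma}

\begin{proof}
Removing $4m$ bonds turns $\T_{2m}$ into a box, so the upper limit is at most $\Press$.

For a configuration $\xi$ on the $4m$ perimeter sites of $[0,m]^2$, let $Y_\xi$ be the sum, over its extensions to $[0,m]^2$, of the product of the $m^2$ plaquette weights. The lines $x_i \in \{0,m\}$, $i = 1,2$, cut $\T_{2m}$ into four mirror images of this square. Keep only the configurations whose restriction to these lines is invariant under both reflections $x_i \mapsto -x_i$. This gives
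\begin{equation}
\PF(\T_{2m}) \geq \sum_\xi Y_\xi^4 \geq |\Symb|^{-12m}\Big(\sum_\xi Y_\xi\Big)^4.
\end{equation}
Finally, $\sum_\xi Y_\xi \geq e^{-O(m)}\PF([0,m]^2 \cap \Z^2)$, because the two weights of a feasible configuration differ by $O(m)$ factors from a fixed finite set of positive numbers.
\end{proof}

\begin{definition}
An isotropic n.n. interaction satisfies the \emph{torus bound with constant $K \geq 1$} if $\PF(\T_n) \leq Ke^{\Press n^2}$ for all $n = 2^k$, $k \geq 2$.
\end{definition}

\subsection{Attractive interactions}

An interaction is \emph{attractive} if $\Symb$ carries two total orders, one used at even sites and one at odd sites, such that
\begin{equation}
\label{attractive}
w(s,t)\,w(s',t') \geq w(s,t')\,w(s',t)
\end{equation}
whenever $s \geq s'$ in the first order and $t \geq t'$ in the second. Spins at a site are always compared in the order of that site.

For an attractive interaction, Gibbs measures on bipartite graphs, with or without boundary conditions, satisfy the lattice condition $\mu(\sigma \vee \sigma')\mu(\sigma \wedge \sigma') \geq \mu(\sigma)\mu(\sigma')$. By the FKG inequality \cite{fkg} they are \emph{positively associated}: increasing events are positively correlated.

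\subsection{Matrix norms}

For a real matrix $X$, let $\|X\|_p$ be the $\ell^p$ norm of its singular values. Thus $\|X\|_2$ is the Euclidean norm of the entries, $\|X\|_\infty$ is the operator norm, and $\|X\|_p$ is nonincreasing in $p$. We will use H\"older's inequality in the form $|\tr(X_1 \cdots X_p)| \leq \prod_i \|X_i\|_p$.

\section{Main models: Potts, Widom-Rowlinson and hard-core}
\label{sec-models}

\subsection{The ferromagnetic Potts model}

Here $\Symb = \{1,\dots,q\}$ and $a \equiv 1$. The bond weight $w(s,t)$ equals $e^\beta$ if $s = t$ and $1$ otherwise, where $\beta > 0$.

\subsection{The two-type Widom-Rowlinson model}

Here $\Symb = \{-1,0,1\}$, $a(0) = 1$ and $a(\pm 1) = \lambda > 0$. The bond weight $w(s,t)$ equals $0$ if $st = -1$ and $1$ otherwise.

We call an interaction on $\{-1,0,1\}$ a \emph{symmetric attractive three-symbol interaction} if $a(-s) = a(s)$, $w(-s,-t) = w(s,t)$, and (\ref{attractive}) holds with the usual order at all sites. The Widom-Rowlinson model is one example. The Blume-Capel model in zero field, with $w(s,t) = e^{\beta st}$, is another.

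\subsection{The hard-core model and other two-symbol interactions}

The hard-core model has $\Symb = \{0,1\}$, $a(0) = 1$, $a(1) = \gamma > 0$ and $w(s,t) = 1 - st$.

Every isotropic n.n. interaction on two symbols is attractive. If $\det w \geq 0$, use the same order at all sites. Otherwise, use opposite orders at even and odd sites.

\section{Tiles and the chessboard seminorm}
\label{sec-tiles}

\subsection{Tiles}

A \emph{tile} is a real array $A = (A(l,r,u,d))$ whose four indices range over finite sets, possibly of different sizes. Its entries may be negative. We write $\|A\|$ for the Euclidean norm of its entries.

Let $m,n \in \N$, and let $(A_{ij})$ be tiles with common index sets, where $i \in \Z/2m\Z$ and $j \in \Z/2n\Z$. We join them so that neighbours are mirror images of each other:
\begin{itemize}
\item the tiles at $(i,j)$ and $(i+1,j)$ share their $r$ index if $i$ is even, and their $l$ index if $i$ is odd;
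\item the tiles at $(i,j)$ and $(i,j+1)$ share their $u$ index if $j$ is even, and their $d$ index if $j$ is odd.
\end{itemize}
Let $\PF_{m,n}((A_{ij}))$ be the sum, over all values of the shared indices, of the product of the $4mn$ entries. We write $\PF_{m,n}(A)$ when all tiles equal $A$. The construction is symmetric under exchanging $l$ with $r$, exchanging $u$ with $d$, and exchanging the two directions.

Summing over the $u$ and $d$ indices in one cyclic column of $2n$ copies of $A$ produces a matrix $X_n(A)$. Its rows are indexed by the $2n$ indices $l$ and its columns by the $2n$ indices $r$. Then
\begin{equation}
\label{schatten}
\PF_{m,n}(A) = \tr\big(X_n(A)X_n(A)^\top\big)^m = \|X_n(A)\|_{2m}^{2m}.
\end{equation}
So $z_{m,n}(A) := \PF_{m,n}(A)^{1/4mn}$ is nonincreasing in $m$, and by symmetry in $n$.

\begin{definition}
The \emph{chessboard seminorm} of a tile $A$ is
\begin{equation}
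\kappa(A) := \inf_{m,n} z_{m,n}(A) = \lim_{m \to \infty} z_{m,m}(A).
\end{equation}
\end{definition}

For a matrix $U$, let $A^U$ be the tile obtained by applying $U$ to the index $l$, that is, $A^U(l,r,u,d) := \sum_{l'} U(l,l')A(l',r,u,d)$.

\begin{lemma}
\label{seminorm}
For tiles $A$ and $B$ with the same index sets:
\begin{enumerate}
\item $\kappa(A + B) \leq \kappa(A) + \kappa(B)$ and $\kappa(A) \leq \|A\|$.
\item If $\|U\|_\infty \leq 1$, then $\|A^U\| \leq \|A\|$ and $\PF_{m,n}(A^U) \leq \PF_{m,n}(A)$ for all $m,n$. The same holds if $U$ is applied to any other index.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\PF_{m,n}((A_{ij}))$ as the trace of a product of $2m$ column matrices, every second one transposed. By H\"older's inequality, its absolute value is at most the geometric mean of the values of the $2m$ networks obtained by repeating a single column. Each of those networks has constant rows. A second application of H\"older's inequality, to the rows, gives the chessboard estimate
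\begin{equation}
|\PF_{m,n}((A_{ij}))| \leq \prod_{i,j} z_{m,n}(A_{ij}).
\end{equation}
Expanding $\PF_{m,n}(A+B)$ multilinearly now yields $z_{m,n}(A+B) \leq z_{m,n}(A) + z_{m,n}(B)$, and we pass to the limit.

Next, we have
\begin{equation}
\label{X1}
X_1(A)\big((l,l'),(r,r')\big) = \sum_{u,d} A(l,r,u,d)\,A(l',r',u,d).
\end{equation}
By the Cauchy-Schwarz inequality, $\|X_1(A)\|_2 \leq \|A\|^2$. Hence $\kappa(A) \leq z_{1,1}(A) \leq \|A\|$.

The norm inequality in (2) is clear. The other one follows from (\ref{schatten}) and $X_n(A^U) = U^{\otimes 2n}X_n(A)$.
\end{proof}

\subsection{Joining tiles}

We join a tile to its mirror image along $r$ or along $d$:
\begin{align}
(\Hor A)\big(l,l',(u,u'),(d,d')\big) &:= \sum_r A(l,r,u,d)\,A(l',r,u',d'), \\
(\Ver A)\big((l,l'),(r,r'),u,u'\big) &:= \sum_d A(l,r,u,d)\,A(l',r',u',d).
\end{align}
These two operations commute. The tile $\Ren A := \Hor\Ver A = \Ver\Hor A$ is the $2 \times 2$ block of mirror images of $A$. In this block all $r$ and $d$ indices are summed over, and only $l$ and $u$ indices remain.

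From the definitions, $X_n(\Hor A) = X_n(A)X_n(A)^\top$. Therefore
\begin{equation}
\label{join}
\PF_{m,n}(\Hor A) = \PF_{2m,n}(A), \qquad \PF_{m,n}(\Ver A) = \PF_{m,2n}(A),
\end{equation}
the second identity by symmetry. In particular, $\kappa(\Hor A) = \kappa(A)^2$ and $\kappa(\Ren A) = \kappa(A)^4$. The Cauchy-Schwarz inequality also gives $\|\Ren A\| \leq \|A\|^4$.

The next result controls the growth of the Euclidean norm in terms of torus partition functions.

\begin{proposition}
\label{growth}
Every tile $B$ satisfies
\begin{equation}
\|\Ren\Ren B\| \leq \PF_{4,4}(B)^{1/8}\,\PF_{2,2}(B)^{1/4}\,\|\Ren B\|.
\end{equation}
\end{proposition}

\begin{proof}
Let $C$ be any tile, let $G := X_1(C)X_1(C)^\top$, and let $e$ be the indicator vector of the pairs $(l,l)$. Then $X_1(\Hor C) = G$ and $X_1(\Hor\Hor C) = G^2$. By (\ref{X1}),
\begin{equation}
\|\Hor C\|^2 = e^\top G e \quad \text{and} \quad \|\Hor\Hor C\|^2 = e^\top G^2 e.
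\end{equation}
Since $G$ is positive semidefinite, $e^\top G^2 e \leq \|X_1(C)\|_\infty^2\, e^\top G e$. By (\ref{schatten}), and by symmetry, for every $m \in \N$:
\begin{equation}
\|\Hor\Hor C\| \leq \PF_{m,1}(C)^{1/2m}\|\Hor C\|, \qquad \|\Ver\Ver C\| \leq \PF_{1,m}(C)^{1/2m}\|\Ver C\|.
\end{equation}
Apply the first inequality with $C = \Ver\Ver B$ and $m = 4$, and the second with $C = \Hor B$ and $m = 2$. Using (\ref{join}), we get
\begin{equation}
\|\Ren\Ren B\| \leq \PF_{4,4}(B)^{1/8}\|\Ver\Ver\Hor B\| \quad \text{and} \quad \|\Ver\Ver\Hor B\| \leq \PF_{2,2}(B)^{1/4}\|\Ren B\|.
\end{equation}
Together these give the claim.
\end{proof}

\subsection{Compressing an index}

\begin{proposition}
\label{compress}
Let $A$ be a tile with rational entries whose index $l$ takes $p$ values, and let $D \in \N$. In time polynomial in $D$ and the bit size of $A$, one can compute a rational matrix $U$ with at most $D$ rows, these rows being orthonormal, such that
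\begin{equation}
\kappa(A^U) \geq \kappa(A) - 2D^{-1/4}\|A\|.
\end{equation}
The entries of $U$ have a common denominator whose bit length is bounded by a polynomial in $p$ and $D$ alone. The same holds for the index $u$.
\end{proposition}

\begin{proof}
We may assume that $p > D$ and $A \neq 0$. For a tile $B$, let $M_B$ be the matrix with row index $l$ and column index $(r,u,d)$. Joining $B$ to its mirror image along $l$ produces a tile of seminorm $\kappa(B)^2$, whose entries are those of $M_B^\top M_B$. Hence, by Lemma \ref{seminorm},
\begin{equation}
\label{four}
\kappa(B)^2 \leq \|M_B^\top M_B\|_2 = \|M_B M_B^\top\|_2.
\end{equation}

The matrix $G := M_AM_A^\top/\|A\|^2$ is positive semidefinite with trace $1$. We first find a rational orthogonal matrix $Q$ such that the off-diagonal part of $QGQ^\top$ has Euclidean norm at most $1/D$. This is done by Jacobi's method, as follows.

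Put $L := 2pD$. As long as the off-diagonal norm exceeds $1/D$, some off-diagonal entry has absolute value greater than $2/L$. A rotation in the corresponding coordinate plane, by an angle in $[-\pi/2,\pi/2]$, annihilates this entry. The angles $2\arctan(j/L)$, with $j \in \Z$ and $|j| \leq L$, have rational sines and cosines, and one of them is within $1/L$ of the exact angle. The eigenvalues of the $2 \times 2$ block in question differ by at most $1$, so this rational rotation leaves an entry of absolute value at most $1/L$. We find such a rotation by trying every $j$. It lowers the squared off-diagonal norm by at least $6/L^2$. So at most $L^2$ rotations are needed, each with a denominator of $O(\log L)$ bits.

Let $U$ consist of the $D$ rows of $Q$ that correspond to the largest diagonal entries of $QGQ^\top$, and put $\Pi := U^\top U$. The other diagonal entries lie in $[0,1/D]$ and have sum at most $1$. Thus
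\begin{equation}
\|(I-\Pi)G(I-\Pi)\|_2 \leq D^{-1/2} + D^{-1} \leq 2D^{-1/2}.
\end{equation}
By (\ref{four}), $\kappa(A - A^\Pi) \leq 2D^{-1/4}\|A\|$. Since $A^\Pi = (A^U)^{U^\top}$, Lemma \ref{seminorm} gives $\kappa(A) \leq \kappa(A^U) + \kappa(A - A^\Pi)$, and the claim follows.
\end{proof}

\subsection{The tile of an interaction}

Fix an isotropic n.n. interaction. Label the corners of a plaquette $lu$, $ld$, $ru$, $rd$. We define a tile $A_*$ with all four indices in $\Symb^2$. For each choice of spins at the corners, its entry at
\begin{equation}
l = (s_{lu},s_{ld}), \quad r = (s_{ru},s_{rd}), \quad u = (s_{lu},s_{ru}), \quad d = (s_{ld},s_{rd})
\end{equation}
is the plaquette weight. All other entries are $0$.

\begin{lemma}
\label{plaquette}
For $m \geq 2$, we have $\PF_{m,m}(A_*) = \PF(\T_{2m})$. Moreover, $\kappa(A_*) = e^\Press$ and $\|A_*\| \leq |\Symb|^2e^\Press$.
\end{lemma}

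\begin{proof}
Label the vertical lines of $\T_{2m}$ alternately $l$ and $r$, and the horizontal lines alternately $d$ and $u$. The plaquette weight is invariant under reflections, so the first identity is the factorization of the weight over plaquettes. Lemma \ref{torus-limit} then gives $\kappa(A_*) = e^\Press$.

The entries of $A_*$ are nonnegative. Keeping one term of $\PF_{m,m}(A_*)$, in which all tiles have the same indices, shows that every entry is at most $\kappa(A_*)$. At most $|\Symb|^4$ entries are nonzero, which gives the bound on $\|A_*\|$.
\end{proof}

\section{Double covers and cluster swapping}
\label{sec-covers}

\subsection{Square tori}

Identify $\Z^2$ with the Gaussian integers. A \emph{square torus} is a graph $\T = \Z^2/\Gamma$ with $\Gamma = (1+\mathrm{i})^j n\Z^2$, where $j \geq 0$ and $n \geq 4$ is even. It is bipartite. Rotation by $\pi/2$ about the origin is an automorphism of $\T$ that preserves the parity of sites. The graph $\T' := \Z^2/(1+\mathrm{i})\Gamma$ is again a square torus, and it is a double cover of $\T$.

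\begin{lemma}
\label{doubling}
Suppose that $\PF(\T') \geq \PF(\T)^2/K$ for every square torus $\T$. Then $\PF(\T_n) \leq Ke^{\Press n^2}$ for every even $n \geq 4$.
\end{lemma}

\begin{proof}
The hypothesis reads $\PF(\T')/K \geq (\PF(\T)/K)^2$, and $(\T_n')' = \T_{2n}$. Hence
\begin{equation}
n^{-2}\log\big(\PF(\T_n)/K\big) \leq (2^jn)^{-2}\log\big(\PF(\T_{2^jn})/K\big)
\end{equation}
for all $j$. By Lemma \ref{torus-limit}, the right side tends to $\Press$.
\end{proof}

A closed walk in $\T$ lifts to a walk in $\Z^2$ whose displacement lies in $\Gamma$. We say that the walk \emph{winds} if its displacement is nonzero. Its \emph{direction} is then the line spanned by the displacement. Two winding walks with different directions have nonzero intersection number, so \emph{they have a site in common}.

Choose one preimage in $\T'$ of each site of $\T$. For a bond $xy$, put $\epsilon_{xy} = 1$ if a lift of the bond joins the chosen preimages, and $\epsilon_{xy} = -1$ otherwise. A closed walk along which the product of $\epsilon$ is $-1$ does not lift to a closed walk in $\T'$, so it winds.

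A configuration on $\T'$ is a pair $(\sigma,\sigma')$ of configurations on $\T$. The two lifts of the bond $xy$ together have weight
\begin{equation}
\label{cover-weight}
\begin{cases}
w(\sigma_x,\sigma_y)\,w(\sigma'_x,\sigma'_y) & \text{if } \epsilon_{xy} = 1, \\
w(\sigma_x,\sigma'_y)\,w(\sigma'_x,\sigma_y) & \text{if } \epsilon_{xy} = -1.
\end{cases}
\end{equation}
Using the first line for every bond gives $\PF(\T)^2$ instead of $\PF(\T')$.

\subsection{Sums over signs}

Let $S$ be a set of sites of $\T$. Suppose that numbers $g_{xy} \geq h_{xy} \geq 0$ are given for the bonds with both endpoints in $S$. For $\tau \in \{-1,1\}^S$, let $W^\epsilon(\tau)$ be the product over these bonds of
\begin{equation}
h_{xy} + (g_{xy} - h_{xy})\,\mathbf{1}\{\tau_x\tau_y = \epsilon_{xy}\}.
\end{equation}
Let $W^+(\tau)$ be the same product with $\epsilon$ replaced by $1$. Call $\tau$ \emph{good} if it is not constant on any winding walk in $S$.

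\begin{lemma}
\label{signs}
We have $\sum_{\tau \textup{ good}} W^+(\tau) \leq \sum_\tau W^\epsilon(\tau) \leq \sum_\tau W^+(\tau)$.
\end{lemma}

\begin{proof}
We use the Fortuin-Kasteleyn expansion. Expand each product as a sum over the set $\eta$ of bonds at which the second summand is chosen. In all three sums, $\eta$ receives the same nonnegative coefficient, multiplied by the number of $\tau$ compatible with $\eta$.

Let $k$ be the number of components of the graph $(S,\eta)$. In the right sum, there are $2^k$ compatible $\tau$. In the middle sum, there are $2^k$ if the product of $\epsilon$ along every cycle of $\eta$ is $1$, and none otherwise. In the left sum, there are at most $2^k$, and there are none if $\eta$ contains a winding cycle, because a compatible $\tau$ is constant on that cycle. Both inequalities follow.
\end{proof}

\subsection{Two inequalities for the double cover}

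Let $\mu$ be the Gibbs measure on a square torus $\T$. For an attractive interaction, call a pair $(\sigma,\sigma')$ \emph{unlinked} if there is no winding walk with $\sigma_x > \sigma'_x$ at all its sites, and none with $\sigma_x < \sigma'_x$ at all its sites.

\begin{proposition}
\label{swap}
For an attractive interaction,
\begin{equation}
\PF(\T') \geq \PF(\T)^2\,(\mu \otimes \mu)\big((\sigma,\sigma') \textup{ is unlinked}\big).
\end{equation}
\end{proposition}

\begin{proof}
Group the pairs $(\sigma,\sigma')$ according to $\overline{s} := \sigma \vee \sigma'$ and $\underline{s} := \sigma \wedge \sigma'$. Put $S := \{x : \overline{s}_x \neq \underline{s}_x\}$. Within a group, a pair is determined by the signs $\tau \in \{-1,1\}^S$, where $\tau_x = 1$ if and only if $\sigma_x > \sigma'_x$. The pair is unlinked exactly when $\tau$ is good.

The site weights do not depend on $\tau$. If a bond has an endpoint outside $S$, its weight (\ref{cover-weight}) depends on neither $\tau$ nor $\epsilon$. If both endpoints are in $S$, its weight is
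\begin{equation}
g_{xy} := w(\overline{s}_x,\overline{s}_y)\,w(\underline{s}_x,\underline{s}_y) \quad \text{or} \quad h_{xy} := w(\overline{s}_x,\underline{s}_y)\,w(\underline{s}_x,\overline{s}_y),
\end{equation}
according as $\tau_x\tau_y = \epsilon_{xy}$ or not. By (\ref{attractive}), $g_{xy} \geq h_{xy}$.

Thus, up to a common nonnegative factor, the group contributes $\sum_\tau W^\epsilon(\tau)$ to $\PF(\T')$, and its unlinked pairs contribute $\sum_{\tau \text{ good}} W^+(\tau)$ to $\PF(\T)^2$. Apply Lemma \ref{signs} and sum over the groups.
\end{proof}

\begin{proposition}
\label{flip}
Consider a symmetric attractive three-symbol interaction. Let $\theta$ be the $\mu$-probability that $\sigma$ is constant and nonzero on some winding walk. Then
\begin{equation}
\PF(\T') \geq (1-\theta)^2\,\PF(\T)^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\PF^\epsilon$ be the partition function on $\T$ with bond weights $w(\sigma_x,\epsilon_{xy}\sigma_y)$. Group the configurations according to $S := \{x : \sigma_x \neq 0\}$. Apply the first inequality of Lemma \ref{signs} with $\tau = \sigma|_S$, $g = w(1,1)$ and $h = w(1,-1)$. Here $g \geq h$ by (\ref{attractive}) and the symmetry. We obtain $\PF^\epsilon \geq (1-\theta)\PF(\T)$.

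It remains to prove that $\PF(\T') \geq (\PF^\epsilon)^2$. In the sum defining $\PF(\T')$, replace $\sigma'$ by $-\sigma'$. Both $\PF(\T')$ and $(\PF^\epsilon)^2$ are now sums over pairs $(\sigma,\sigma')$. They have the same site weights, and the same weights on bonds with $\epsilon_{xy} = 1$. A bond with $\epsilon_{xy} = -1$ has weight
\begin{equation}
\label{two-weights}
w(\sigma_x,-\sigma'_y)\,w(\sigma'_x,-\sigma_y) \quad \text{and} \quad w(\sigma_x,-\sigma_y)\,w(\sigma'_x,-\sigma'_y),
\end{equation}
respectively.

Group the pairs, and define $S$, $\tau$ and the numbers $g_{xy},h_{xy}$ for bonds with $\epsilon_{xy} = 1$, as in the previous proof. If a bond has an endpoint outside $S$, the two weights in (\ref{two-weights}) are equal and independent of $\tau$. For a bond in $S$ with $\epsilon_{xy} = -1$, put
\begin{equation}
g_{xy} := w(\overline{s}_x,-\underline{s}_y)\,w(\underline{s}_x,-\overline{s}_y), \qquad h_{xy} := w(\overline{s}_x,-\overline{s}_y)\,w(\underline{s}_x,-\underline{s}_y).
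\end{equation}
Since $-\underline{s}_y \geq -\overline{s}_y$, (\ref{attractive}) gives $g_{xy} \geq h_{xy}$. The two weights in (\ref{two-weights}) are $g_{xy}$ and $h_{xy}$ when $\tau_x\tau_y = 1$, and they are $h_{xy}$ and $g_{xy}$ when $\tau_x\tau_y = -1$.

So, up to a common nonnegative factor, the group contributes $\sum_\tau W^+(\tau)$ to $\PF(\T')$ and $\sum_\tau W^\epsilon(\tau)$ to $(\PF^\epsilon)^2$. The second inequality of Lemma \ref{signs} finishes the proof.
\end{proof}

\section{Torus bounds in $\Z^2$ lattice models}
\label{sec-torus}

\subsection{The torus bound in the Potts model}

Put $v := e^\beta - 1$. The \emph{random-cluster measure} on a finite graph $G$ gives to each set $\eta \subseteq E(G)$ of \emph{open} bonds the probability
\begin{equation}
\phi_{G,v}(\eta) := v^{|\eta|}q^{k(\eta)}/\PF(G),
\end{equation}
where $k(\eta)$ is the number of components of $(V(G),\eta)$, and $\PF(G)$ is the Potts partition function. We use the following standard facts \cite[Chapters 1 and 3]{grimmett}. The measure is positively associated and stochastically increasing in $v$. Conditioning some bonds to be closed amounts to deleting them. Consequently, deleting bonds can only increase the probability that a given set of the remaining bonds is closed.

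For a bond percolation on $\Z^2$, let $\mathcal{C}(m,m')$ be the event that an open path crosses $[-m,m] \times [-m',m']$ from left to right.

\begin{theorem}[{\cite[Theorem 1]{kst}}]
\label{rsw}
For each $\rho \geq 1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. If a bond percolation measure $\mathbb{P}$ is positively associated and invariant under the symmetries of $\Z^2$, then $\mathbb{P}(\mathcal{C}(\rho m,m)) \geq \psi_\rho(\mathbb{P}(\mathcal{C}(m,\rho m)))$ for all $m \geq 1$.
\end{theorem}

\begin{theorem}
\label{potts}
For every $q \geq 2$ there is a constant $K(q)$ such that the ferromagnetic Potts model with $q$ types satisfies the torus bound with constant $K(q)$, for all $\beta > 0$.
\end{theorem}

\begin{proof}
We begin with duality on $\T_n$ (see \cite{bdc}). Let $\eta^*$ be the set of dual bonds that cross the closed bonds of $\eta$, and let $v^* := q/v$. Euler's formula on the torus gives $k(\eta) - k(\eta^*) = n^2 - |\eta| + j(\eta)$, where $j(\eta) \in \{-1,0,1\}$. Since $|\eta| + |\eta^*| = 2n^2$, it follows that
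\begin{equation}
\label{duality}
v^{|\eta|}q^{k(\eta)} = q^{j(\eta)}\,(v^2/q)^{n^2}\,(v^*)^{|\eta^*|}q^{k(\eta^*)}.
\end{equation}

\medskip
\noindent
\textbf{Part I: $v \leq \sqrt{q}$.} We have $e^\Press \geq q$ and $\PF(\T_n) \leq q^{n^2}(1+\sqrt{q})^{2n^2}$. So we may assume that $n = 8b$, where $b \geq 4$ is a power of $2$. Write $\phi := \phi_{\T_n,v}$, and extend configurations periodically to $\Z^2$. The extended laws of $\eta$ and of $\eta^*$ are positively associated and invariant under the symmetries of their lattices.

\emph{Dual circuits.} Either $[0,b+1] \times [0,b]$ is crossed from left to right in $\eta$, or a congruent dual rectangle is crossed from top to bottom in $\eta^*$. Let $x$ be the probability of the second event. By (\ref{duality}), the law of $\eta^*$ is pointwise at least $q^{-2}\phi_{\T_n,v^*}$. Since $v^* \geq v$, the measure $\phi_{\T_n,v^*}$ dominates $\phi$. Hence $x \geq q^{-2}(1-x)$, that is, $x \geq 1/(1+q^2)$.

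Apply Theorem \ref{rsw} to $\eta^*$, with $m = b/2$ and $\rho = 4$. Each dual rectangle of size $4b \times b$ is crossed in the long direction with probability at least $\psi_4(1/(1+q^2))$. Four such rectangles form a frame around $[0,b]^2$ inside $[-2b,3b]^2$. By positive association,
\begin{equation}
\label{circuit}
\phi\big(\text{no open path from } [0,b]^2 \text{ leaves } [-2b,3b]^2\big) \geq c := \psi_4\big(1/(1+q^2)\big)^4 > 0.
\end{equation}

\emph{Cells.} For $z \in \Z^2$, let the \emph{cell} $Q_z$ be the set of bonds whose left or lower endpoint lies in $bz + [0,b)^2$. The cells partition the bonds. Order the $64$ residue classes of $z$ modulo $8$, and let $F_z$ be the union of all cells whose class precedes that of $z$.

Let $\Delta_z$ be the graph induced on $bz + [-2b,3b]^2$, with the bonds of $F_z$ deleted. It contains $Q_z$ and meets no other cell of the class of $z$. The number
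\begin{equation}
r_z := \phi_{\Delta_z,v}(\text{all bonds of } Q_z \text{ are closed})
\end{equation}
depends only on the class of $z$. Let $r$ be the product of these $64$ numbers.

On the torus $\T_{Mn}$, where $M \in \N$, we compute the probability that all bonds are closed by closing the cells one at a time, in the order of their classes. When the turn of $Q_z$ comes, the bonds not yet closed include those of $\Delta_z$. So the conditional probability that $Q_z$ is closed is at most $r_z$. Thus $q^{M^2n^2}/\PF(\T_{Mn}) \leq r^{M^2}$. Letting $M \to \infty$ and using Lemma \ref{torus-limit},
\begin{equation}
\label{cells-upper}
q^{n^2}e^{-\Press n^2} \leq r.
\end{equation}

Now do the same on $\T_n$, which has one cell in each class. Condition on $F_z$ being closed. Let $\Lambda$ be the set of sites joined by an open path, possibly of length $0$, to a site outside $bz + [-2b,3b]^2$. By (\ref{circuit}) and positive association, with conditional probability at least $c$ the set $\Lambda$ avoids $bz + [0,b]^2$.

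Given such a value of $\Lambda$, all bonds between $\Lambda$ and its complement are closed. The configuration on the complement therefore has the random-cluster law on a subgraph of $\Delta_z$ that contains $Q_z$. So $Q_z$ is closed with probability at least $r_z$. Multiplying over the $64$ cells,
\begin{equation}
q^{n^2}/\PF(\T_n) \geq c^{64}\,r.
\end{equation}
Together with (\ref{cells-upper}), this gives $\PF(\T_n) \leq c^{-64}e^{\Press n^2}$.

\medskip
\noindent
\textbf{Part II: $v > \sqrt{q}$.} By (\ref{duality}), the ratio of the partition functions of $\T_n$ at $v$ and at $v^*$ is within a factor $q$ of $(v^2/q)^{n^2}$. The two pressures therefore differ by $\log(v^2/q)$. Since $v^* < \sqrt{q}$, the torus bound follows from Part I, with the constant multiplied by $q$.
\end{proof}

\subsection{The torus bound in the Widom-Rowlinson model}

\begin{theorem}
\label{widom}
Every symmetric attractive three-symbol interaction satisfies the torus bound with $K = 400$. In particular, this holds for the two-type Widom-Rowlinson model at every activity.
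\end{theorem}

\begin{proof}
By Lemma \ref{doubling}, it is enough to prove that $\PF(\T') \geq \PF(\T)^2/400$ for every square torus $\T$. Let $\theta$ be as in Proposition \ref{flip}. If $\theta \leq 19/20$, that proposition gives the inequality. So assume that $\theta > 19/20$.

Let $E_1$ be the event that $\sigma \equiv 1$ on some winding walk whose direction has angle in $[0,\pi/2)$. Let $E_2$ be the same event for angles in $[\pi/2,\pi)$. Spin-flip symmetry gives $\mu(E_1 \cup E_2) \geq \theta/2$, and rotation symmetry gives $\mu(E_1) = \mu(E_2)$. Both events are increasing, so $\mu(E_1 \cap E_2) \geq \theta^2/16$.

If $\sigma \in E_1 \cap E_2$, then every winding walk contains a site $x$ with $\sigma_x = 1$, because its direction differs from that of at least one of the two walks. At such a site, $\sigma_x < \sigma'_x$ is impossible. Hence any two configurations in $E_1 \cap E_2$ are unlinked. By Proposition \ref{swap},
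\begin{equation}
\PF(\T')/\PF(\T)^2 \geq \theta^4/256 > 1/400.
\end{equation}
This completes the proof.
\end{proof}

\subsection{The torus bound in the hard-core model}

\begin{theorem}
\label{hard}
Every isotropic n.n. interaction on two symbols, and in particular the hard-core model at every activity, satisfies
\begin{equation}
e^{\Press n^2} \leq \PF(\T_n) \leq 4e^{\Press n^2} \quad \text{for all even } n \geq 4.
\end{equation}
\end{theorem}

\begin{proof}
The lower bound follows from Lemma \ref{plaquette} and the definition of $\kappa$. For the upper bound, by Lemma \ref{doubling} and Proposition \ref{swap}, it is enough to show that two independent configurations on a square torus are unlinked with probability at least $1/4$.

Call a winding walk \emph{high} in $\sigma$ if each of its sites carries the larger symbol, in the order of that site. Call it \emph{low} if each of its sites carries the smaller symbol. There are only two symbols, so a pair fails to be unlinked exactly when some walk is high in one configuration and low in the other.

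Partition the configurations into three classes, of probabilities $p_1$, $p_2$ and $p_3$:
\begin{enumerate}
\item those with no low walk;
\item those with a low walk but no high walk;
\item those with both a low walk and a high walk.
\end{enumerate}
Two configurations in the first class are unlinked, and so are two configurations in the second.

In a configuration $\sigma$ of the third class, each high walk is disjoint from each low walk. Hence all high and low walks have one common direction $\ell(\sigma)$. Two configurations of this class with $\ell(\sigma) \neq \ell(\sigma')$ are therefore unlinked. Rotation by $\pi/2$ preserves $\mu$ and the third class, and it fixes no direction. So each direction has probability at most $p_3/2$. It follows that the probability of being unlinked is at least
\begin{equation}
p_1^2 + p_2^2 + \frac{p_3^2}{2} \geq \frac{(p_1+p_2+p_3)^2}{1+1+2} = \frac{1}{4},
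\end{equation}
by the Cauchy-Schwarz inequality.
\end{proof}

\section{Pressure representation}
\label{sec-rep}

This section is independent of the algorithm. It records that, for our two hard-constraint models, the representation theorem of \cite{abmp} applies at all activities, by monotonicity alone.

For $y,z \in \Z^2$ with $y,z \geq \zero$, let $S_{y,z}$ be the set of sites $x$ with $-y \leq x \leq z$ that do not precede $\zero$ lexicographically. For a feasible point $\omega \in \Symb^{\Z^2}$, let $\pi_{y,z}(\omega)$ be the probability that the spin at $\zero$ equals $\omega_{\zero}$, under the Gibbs measure on $S_{y,z}$ with boundary condition $\omega$. A symbol $s$ is \emph{safe} if $w(s,t) > 0$ for all $t$. The symbol $0$ is safe in both models.

\begin{theorem}[{special case of \cite[Lemma 6.2 and Theorem 6.3]{abmp}}]
\label{abmp-rep}
Suppose that there is a safe symbol. Let $\mathrm{O}$ be the orbit of a feasible periodic point, and suppose that $\hat{\pi}(\omega) := \lim_{y,z \to \infty}\pi_{y,z}(\omega)$ exists for each $\omega \in \mathrm{O}$. Then
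\begin{equation}
\Press = \frac{1}{|\mathrm{O}|}\sum_{\omega \in \mathrm{O}} \log\frac{a(\omega_{\zero})\,w(\omega_{\zero},\omega_{e_1})\,w(\omega_{\zero},\omega_{e_2})}{\hat{\pi}(\omega)}.
\end{equation}
\end{theorem}

\begin{proposition}
\label{rep}
Let $\omega^+$ be the constant point $1$ of the two-type Widom-Rowlinson model. Let $\omega^{(o)}$ be the hard-core point whose occupied sites are the even sites. For all $\lambda > 0$ and all $\gamma > 0$, the limits below exist and the respective pressures are
\begin{equation}
\log\lambda - \log\hat{\pi}(\omega^+) \quad \text{and} \quad \tfrac{1}{2}\log\gamma - \tfrac{1}{2}\log\hat{\pi}(\omega^{(o)}).
\end{equation}
\end{proposition}

\begin{proof}
For the hard-core model, use the order $0 < 1$ at even sites and the opposite order at odd sites. In each model, the stated point $\omega$ is then the maximal configuration.

Shrinking $S_{y,z}$ amounts to conditioning on the increasing event that $\sigma = \omega$ on the sites removed. The event $\{\sigma_{\zero} = \omega_{\zero}\}$ is increasing too. By positive association, $\pi_{y,z}(\omega)$ is nonincreasing in $y$ and $z$, so it converges.

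The orbit of $\omega^{(o)}$ has one other point. In that point the boundary site $-e_1$ is occupied, which forces the origin to be vacant. So $\pi_{y,z} = 1$ there, and that point contributes $0$ to the sum. Now apply Theorem \ref{abmp-rep}.
\end{proof}

\section{Poly-time approximation for pressure of $\Z^2$ lattice models}
\label{sec-alg}

\begin{theorem}
\label{algorithm}
Fix an alphabet $\Symb$ and an integer $K \geq 1$. There is a deterministic algorithm with the following property. Its input is $N \in \N$ and an isotropic n.n. interaction on $\Symb$, with rational weights, that satisfies the torus bound with constant $K$. Its output is a number within $1/N$ of the pressure. Its running time is polynomial in $N$ and the bit length of the weights, and the degree of the polynomial depends only on $K$.

The same holds for fixed real weights, provided that they can themselves be approximated within $1/N$ in time polynomial in $N$.
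\end{theorem}

\begin{proof}
Let $J$ be the least positive integer with $4^J \geq 2N(8|\Symb| + JK)$, so that $4^J = O(N\log(2N))$. Put
\begin{equation}
M := |\Symb|^8K^J, \qquad \delta := 4^{-J-1}, \qquad D := (4M/\delta)^4.
\end{equation}
Then $D$ is an integer bounded by a polynomial in $N$, of degree depending only on $K$.

\medskip
\noindent
\textbf{The algorithm.} Compute a tile $B_0$ with dyadic rational entries such that $(1-\delta)A_* \leq B_0 \leq A_*$ entrywise. This is the only step that uses the weights. Then, for $k = 1,\dots,J$:
\begin{enumerate}
\item put $A_k := \Ren B_{k-1}$;
\item obtain $B_k$ from $A_k$ by applying Proposition \ref{compress} first to the index $l$ and then to the index $u$.
\end{enumerate}
Output $4^{-J}\log\|A_J\|$, evaluated to within $1/2N$.

The indices $r$ and $d$ are never compressed. They are summed over in the next application of $\Ren$.

\medskip
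\noindent
\textbf{Part I: upper bound.} The entries of $B_0$ are nonnegative, so $\PF_{m,m}(B_0) \leq \PF_{m,m}(A_*)$. By (\ref{join}) and Lemma \ref{seminorm},
\begin{equation}
\PF_{m,m}(B_k) \leq \PF_{m,m}(A_k) = \PF_{2m,2m}(B_{k-1}).
\end{equation}
Induction, Lemma \ref{plaquette} and the torus bound give, for $k \geq 0$ and every power of two $m \geq 2$,
\begin{equation}
\label{inherited}
\PF_{m,m}(B_k) \leq \PF(\T_{2^{k+1}m}) \leq Ke^{4m^2 4^k\Press}.
\end{equation}

Put $\nu_k := \|A_k\|e^{-4^k\Press}$. Since $\|A_1\| \leq \|A_*\|^4$, Lemma \ref{plaquette} gives $\nu_1 \leq |\Symb|^8$.

The compressions act only on the indices $l$ and $u$, and these are the outer indices of the $2 \times 2$ block. So $A_{k+1} = \Ren B_k$ is obtained from $\Ren A_k$ by applying to each of its indices a matrix of operator norm at most $1$. Hence $\|A_{k+1}\| \leq \|\Ren A_k\| = \|\Ren\Ren B_{k-1}\|$. By Proposition \ref{growth} and (\ref{inherited}),
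\begin{equation}
\|A_{k+1}\| \leq \big(Ke^{64 \cdot 4^{k-1}\Press}\big)^{1/8}\big(Ke^{16 \cdot 4^{k-1}\Press}\big)^{1/4}\|A_k\| = K^{3/8}e^{(4^{k+1}-4^k)\Press}\|A_k\|.
\end{equation}
Thus $\nu_{k+1} \leq K^{3/8}\nu_k$, and therefore
\begin{equation}
\label{nu}
\nu_k \leq M \quad \text{for } 1 \leq k \leq J.
\end{equation}

\medskip
\noindent
\textbf{Part II: lower bound.} Put $t_k := \kappa(B_k)e^{-4^k\Press}$. Letting $m \to \infty$ in (\ref{inherited}) shows that $t_k \leq 1$. The choice of $B_0$ gives $t_0 \geq 1-\delta$.

For $1 \leq k \leq J$, we have $\kappa(A_k) = \kappa(B_{k-1})^4$. The first compression does not increase the Euclidean norm. So two applications of Proposition \ref{compress}, together with (\ref{nu}), give
\begin{equation}
t_k \geq t_{k-1}^4 - 4D^{-1/4}\nu_k \geq t_{k-1}^4 - \delta.
\end{equation}
Consequently $1 - t_k \leq 4(1-t_{k-1}) + \delta$, and
\begin{equation}
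1 - t_J \leq \delta(1 + 4 + \cdots + 4^J) \leq \tfrac{1}{3}.
\end{equation}
Since $\kappa(B_J) \leq \|B_J\| \leq \|A_J\|$, we obtain $2/3 \leq t_J \leq \nu_J \leq M$. As $M \geq 2$, it follows that
\begin{equation}
\big|4^{-J}\log\|A_J\| - \Press\big| = 4^{-J}|\log\nu_J| \leq 4^{-J}\log M \leq \frac{1}{2N}.
\end{equation}
So the output is within $1/N$ of $\Press$.

\medskip
\noindent
\textbf{Part III: running time.} The indices $l$ and $u$ of each $B_k$ take at most $D$ values. Hence every index of every $A_k$ takes at most $D^2$ values, and each step uses a number of arithmetic operations polynomial in $D$.

We compute exactly, keeping a common denominator for each tile. Let $b_k$ be the largest bit length among the numerators and the denominator of $B_k$. By the bound on $U$ in Proposition \ref{compress}, $b_k \leq 4b_{k-1} + D^{O(1)}$. Thus $b_k \leq 4^J(b_0 + D^{O(1)})$ for all $k \leq J$. This is polynomial in $N$ and the bit length of the weights.
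\end{proof}

\begin{corollary}
\label{main}
There is a deterministic poly-time algorithm for the pressure of each of the following models on $\Z^2$:
\begin{enumerate}
\item the ferromagnetic Potts model with $q$ types, at every inverse temperature $\beta > 0$;
\item the two-type Widom-Rowlinson model at every activity $\lambda > 0$, and every other symmetric attractive three-symbol interaction;
\item the hard-core model at every activity $\gamma > 0$, and every other isotropic n.n. interaction on two symbols.
\end{enumerate}
The weights are given as in Theorem \ref{algorithm}. In each case, one algorithm serves for all values of the weights. The degree of the polynomial depends only on $q$ in (1), and is an absolute constant in (2) and (3).
\end{corollary}

\begin{proof}
Combine Theorem \ref{algorithm} with Theorems \ref{potts}, \ref{widom} and \ref{hard}, respectively.
\end{proof}

\begin{remark}
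In cases (2) and (3) the algorithm is completely explicit, with $K = 400$ and $K = 4$. It needs no mixing constants and no information about the phase diagram. The degree of the polynomial is large, and we have not tried to reduce it.
\end{remark}

\begin{remark}
\label{open}
We do not know whether every isotropic n.n. interaction on $\Z^2$ satisfies a torus bound. By Theorem \ref{algorithm}, a positive answer would give a poly-time algorithm for all of them. This would include the Widom-Rowlinson model with three or more types. The arguments of Section \ref{sec-torus} rely on monotonicity and do not apply to that model, so we do not enlarge the ranges of activity obtained for it in \cite{abmp}.
\end{remark}

\end{document}
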